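\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Osb}{\overline{\Omega^*}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\divg}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Global regularity for generated Jacobian equations]{Sharp global regularity for generated Jacobian equations without uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Aleksandrov solutions of the second boundary value problem for generated Jacobian equations,
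\[ |\det DY(\cdot,u,Du)| = \frac{f}{f^*(Y(\cdot,u,Du))} \text{ in }\Omega, \qquad Y(\cdot,u,Du)(\Omega)=\Omega^*. \]
The generating function satisfies A3w, the densities lie between positive constants, and the domains are convex in the generalised sense. No uniform convexity is assumed. We prove the following in every dimension.
\begin{itemize}
\item Solutions are strictly $g$-convex and belong to $C^{1,\sigma}(\Ob)$ for some $\sigma>0$.
\item If the densities are continuous, solutions belong to $W^{2,p}(\Omega)$ for all $p<\infty$.
\item If the densities are $C^{\alpha}$ and the boundaries are $C^{1,\alpha}$, solutions belong to $C^{2,\alpha}(\Ob)$. The corresponding statement holds at every higher order.
\end{itemize}
The global regularity theorems of Rankin and Trudinger required $C^2$ densities and uniformly convex $C^4$ domains. Our hypotheses on the domains and densities are those of the sharp theorems for the Monge--Amp\`ere equation.
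\end{abstract}

\maketitle

\section{Introduction}

Optimal transport and the design of near-field reflectors and refractors lead to equations with a common structure, which Trudinger \cite{T14} formalised as generated Jacobian equations (GJEs). Given densities $f,f^*$ of equal mass on domains $\Omega,\Omega^*\subset\R^n$, one seeks $u$ satisfying
\begin{gather}
|\det DY(\cdot,u,Du)| = \frac{f}{f^*(Y(\cdot,u,Du))}\quad\text{in }\Omega, \tag{GJE}\label{gje}\\
Y(\cdot,u,Du)(\Omega)=\Omega^*. \tag{2BVP}\label{bvp}
\end{gather}
The mapping $Y$ comes from a generating function $g(x,y,z)$. The choice $g=x\cdot y-z$ gives the Monge--Amp\`ere equation, and $g=c(x,y)-z$ gives optimal transport. Our subject is regularity up to the boundary, and we first recall what is known in these two cases.

For the Monge--Amp\`ere equation on convex domains, Caffarelli \cite{C92} proved global $C^{1,\sigma}$ regularity when the densities lie between positive constants. Global $C^2$ regularity on smooth uniformly convex domains is due to Delano\"e \cite{D}, Urbas \cite{U} and Caffarelli \cite{C96}. Chen, Liu and Wang \cite{CLW21} removed the uniform convexity. Collins and Tong \cite{CT} then found a monotonicity formula which gave $C^{2,\alpha}$ regularity on convex $C^{1,\alpha}$ domains, and $W^{2,p}$ regularity on arbitrary convex domains for Dini continuous densities. Chen, Li and Wang \cite{CLW26} extended the latter result to continuous densities.

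In optimal transport the relevant hypothesis is the condition A3w, the weak form of the condition A3 of Ma, Trudinger and Wang \cite{MTW}. Loeper \cite{L} showed that it is necessary for continuity of optimal maps. Under A3w, Trudinger and Wang \cite{TW} proved global regularity for smooth data on uniformly convex domains. Strict convexity and H\"older continuity of the map were obtained in \cite{FKM,GK15,CW} under additional hypotheses, such as uniform convexity or the existence of a larger convex domain; see \cite{OAI} for closed manifolds. Two recent works treat rough data up to the boundary. Li, Wang and Wang obtained global Sobolev and H\"older estimates under A3w on \emph{uniformly} convex domains (we rely on the account in \cite[\S1]{JLLS}). Hong and Wang \cite{HW} obtained $C^{2,\alpha}$ regularity on convex $C^{1,\alpha}$ domains under the \emph{strict} condition A3.

Less is known for GJEs. Guillen and Kitagawa \cite{GK17} proved interior $C^{1,\sigma}$ regularity under A3w, and Rankin \cite{R22} proved interior $C^{2,\alpha}$ regularity under A3. Jiang and Trudinger \cite{JT} constructed globally smooth solutions. The main theorem of Rankin's thesis \cite[Theorem 6.1]{R} (see also \cite{R23}) is that every Aleksandrov solution lies in $C^3(\Ob)$. It assumes A3w, two further conditions A4w and A5, $C^2$ densities, and uniformly convex $C^4$ domains. Trudinger \cite{T22} subsequently removed A4w.

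We show that the Monge--Amp\`ere results recalled above hold for all GJEs satisfying A3w. The terms in the statement are defined in Section \ref{sec:g}.

\begin{theorem}\label{thm:main}
Let $g$ be a generating function satisfying A3w. Let $f,f^*$ have equal mass and lie between positive constants on $\Omega,\Omega^*$. Let $u$ be a $g$-convex Aleksandrov solution of \eqref{gje} subject to \eqref{bvp}, and assume that $\Omega$ is $g$-convex and $\Omega^*$ is $g^*$-convex with respect to $u$.
\begin{enumerate}
\item[(i)] The function $u$ is strictly $g$-convex and $u\in C^{1,\sigma}(\Ob)$ for some $\sigma>0$. The mapping $T=Y(\cdot,u,Du)$ is a bi-H\"older homeomorphism of $\Ob$ onto $\Osb$.
\item[(ii)] If $f\in C(\Ob)$ and $f^*\in C(\Osb)$, then $u\in W^{2,p}(\Omega)$ for every $p<\infty$.
\item[(iii)] Let $k\geq0$ be an integer and $0<\alpha<1$. If $f\in C^{k,\alpha}(\Ob)$, $f^*\in C^{k,\alpha}(\Osb)$, $\partial\Omega,\partial\Omega^*\in C^{k+1,\alpha}$ and $g\in C^{k+3}$, then $u\in C^{k+2,\alpha}(\Ob)$ and $T$ is a $C^{k+1,\alpha}$ diffeomorphism of $\Ob$ onto $\Osb$.
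\end{enumerate}
In each case the norm of $u$ is bounded in terms of the data and the exponents.
\end{theorem}

Generating functions are $C^4$ by definition. Thus the case $k=1$ contains the regularity theorems of \cite{R,T22}, with $C^{2,\alpha}$ convex domains replacing $C^4$ uniformly convex ones and $C^{1,\alpha}$ densities replacing $C^2$ ones. To our knowledge the theorem is new in optimal transport as well, since it needs neither uniform convexity nor A3. Part (i) requires no convexity of a larger domain, so it gives a version of the theorem of Figalli, Kim and McCann for GJEs, as asked for in \cite[\S4.4]{R}.

The conclusions are sharp already for $g=x\cdot y-z$. Part (ii) fails for $p=\infty$ \cite{CT}. If $\Omega$ is a ball and $f^*$ is constant, the conclusion of (iii) forces $\partial\Omega^*\in C^{k+1,\alpha}$ and $f\in C^{k,\alpha}$. Without A3w, or without convexity of the target, $T$ can be discontinuous \cite{L,MTW}.

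The paper is arranged as follows. Section \ref{sec:g} converts A3w into an approximate convexity inequality, a form of the quantitative quasiconvexity of Guillen and Kitagawa \cite{GK15,GK17}. This is our only use of A3w. In Section \ref{sec:sc} we compare the volumes of sections of $u$ with those of its dual function $v$. The comparison gives the engulfing property up to the boundary, and hence (i).

Section \ref{sec:mono} contains the main step. The idea of controlling boundary sections by a monotonicity formula is due to Collins and Tong \cite{CT}, and the observation that the errors need only be small on average over scales is from \cite{CLW26}. Their formula is derived from the Hessian metric, and its extension in \cite{HW} is carried out under A3. We use a different formula, involving first derivatives only. In the Monge--Amp\`ere case it rests on the identities
\[ x\cdot Du(x)=u(x)+v(y)=y\cdot Dv(y),\qquad y=Du(x). \]
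Under A3w both outer terms still dominate the middle one, up to a small error, and this is all the formula requires. It shows directly that sections of height $h$ have diameter at most $C_\epsilon h^{1/2-\epsilon}$.

On such sections the generating function is almost bilinear. In Section \ref{sec:blow} we classify the blow-ups and prove (ii). In Section \ref{sec:schauder} we prove (iii) by an $\epsilon$-regularity argument.

\subsection*{Conventions}
\begin{enumerate}
\item The \emph{data} are $n,g,\Omega,\Omega^*,f,f^*$ and the interval $J_0$ in Definition \ref{def:sol}. Constants $C$ depend only on the data unless indicated otherwise, and $a\simeq b$ means $C^{-1}a\leq b\leq Ca$.
\item Repeated indices are summed, $W^{ij}$ denotes the entries of $W^{-1}$, and $\gamma$ is the outer unit normal.
\item The \emph{dual} of a statement is obtained by exchanging $(x,\Omega,u,g,f)$ with $(y,\Omega^*,v,g^*,f^*)$.
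\end{enumerate}

\section{Generating functions and $g$-convexity}\label{sec:g}

\subsection{Generating functions}
We use the framework of \cite[Chapter 2]{R}.

\begin{definition}
A \emph{generating function} is a function $g$ with the following properties.

\textbf{A0.} $g\in C^4(\overline\Gamma)$, where $\Gamma\subset\R^n\times\R^n\times\R$ is bounded and open and each $I_{x,y}=\{z;(x,y,z)\in\Gamma\}$ is an interval. There are domains $U,V$ and an open interval $J$ with $J\subset g(x,y,I_{x,y})$ for $x\in\overline U$, $y\in\overline V$.

\textbf{A1.} For each $x$ the map $(y,z)\mapsto(g,g_x)$ is injective. The set $\mathcal U=\{(x,g,g_x)\}$, taken over $\Gamma$, is convex in its last variable.

\textbf{A1$^*$.} For each $(y,z)$ the map $x\mapsto Q(x,y,z):=-g_y/g_z$ is injective with convex image.

\textbf{A2.} On $\overline\Gamma$ we have $g_z<0$ and $\det E\neq0$, where $E_{ij}=g_{x_iy_j}+g_{x_iz}Q_j$.
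\end{definition}

The inverse of the map in A1 is written $(Y,Z)(x,s,p)$, and we put $A(x,s,p)=g_{xx}(x,Y,Z)$. Our one further hypothesis is

\textbf{A3w.} $D_{p_kp_l}A_{ij}\xi_i\xi_j\eta_k\eta_l\geq0$ on $\mathcal U$ whenever $\xi\cdot\eta=0$.

\noindent Splitting $\eta$ into components parallel and orthogonal to $\xi$ gives, for all $\xi,\eta$,
\begin{equation}\label{a3w}
D_{p_kp_l}A_{ij}\xi_i\xi_j\eta_k\eta_l\geq-C|\xi||\eta||\xi\cdot\eta|.
\end{equation}

The dual generating function is defined by $g(x,y,g^*(x,y,s))=s$. We set
\[ P(x,y,s)=g_x(x,y,g^*(x,y,s))=-g^*_x/g^*_s, \]
and note that $g^*_y=Q$ and $P_y=E$. With $x$ and $y$ exchanged, and $P$ in place of $Q$, the function $g^*$ satisfies A1, A1$^*$ and A2. It satisfies A3w whenever $g$ does; see \cite{T14} or \cite[Lemma A.2]{R}.

\subsection{Aleksandrov solutions}
Let $\Omega\subset U$ and $\Omega^*\subset V$ be domains. Equality is allowed.

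\begin{definition}\label{def:sol}
Fix a compact interval $J_0\subset J$. A \emph{support} of $u:\Omega\to\R$ at $x_0$ is a function $g(\cdot,y_0,z_0):\Ob\to J_0$, with $y_0\in\overline V$, which lies below $u$ and equals $u$ at $x_0$. The set of such $y_0$ is denoted $Yu(x_0)$. We call $u$ \emph{$g$-convex} if it has a support at every point, and \emph{strictly} $g$-convex if moreover each support touches at only one point.

Suppose $\int_\Omega f=\int_{\Omega^*}f^*$ and extend $f^*$ by zero. A $g$-convex $u$ is an \emph{Aleksandrov solution} of \eqref{gje} subject to \eqref{bvp} if $\int_{Yu(\omega)}f^*=\int_\omega f$ for all Borel $\omega\subset\Omega$.

The domain $\Omega$ is \emph{$g$-convex with respect to $u$} if $Q(\Omega,y,z)$ is convex for every support $g(\cdot,y,z)$. The domain $\Omega^*$ is \emph{$g^*$-convex with respect to $u$} if $P(x,\Omega^*,u(x))$ is convex for every $x\in\Omega$.
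\end{definition}

The interval $J_0$ keeps the supports away from $\partial\Gamma$. This is the ``very nice'' condition of \cite{GK17}, which is part of the definition of $g$-convexity in \cite{R}; we have made its compactness explicit. The set $\Gamma_0=\{(x,y,g^*(x,y,s));\,x\in\Ob,\ y\in\overline V,\ s\in J_0\}$ is a compact subset of $\Gamma$.

From now on $u$ is as in Theorem \ref{thm:main}. Being a supremum of supports, it extends as a Lipschitz function to $\Ob$. By A1, $Yu$ is single valued wherever $u$ is differentiable. If $\omega$ is the set of such points which are mapped into a Borel set $\omega^*$, then $\int_\omega f\leq\int_{\omega^*}f^*$. Since the total masses agree, it follows that
\begin{equation}\label{push}
(Yu)_\#(f\,dx)=f^*\,dy.
\end{equation}

Define the Lipschitz function $v(y)=\max_{x\in\Ob}g^*(x,y,u(x))$ on $\Osb$. By \eqref{push}, $g(\cdot,y,v(y))$ is a support for a dense set of $y\in\Osb$. Hence $(x,y,v(y))\in\Gamma_0$ for all $(x,y)\in\Ob\times\Osb$, and we may define
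\[ H(x,y)=u(x)-g(x,y,v(y)),\qquad H^*(x,y)=v(y)-g^*(x,y,u(x)). \]
These functions are nonnegative and Lipschitz, and $H\simeq H^*$ by A2. By \eqref{push} and compactness, the set $\{H=0\}$ projects onto both $\Ob$ and $\Osb$. The \emph{sections} are
\[ S_h(y)=\{x\in\Ob;H(x,y)\leq h\},\qquad S^*_h(x)=\{y\in\Osb;H(x,y)\leq h\}. \]

For $y\in\Osb$ we call $q=Q(x,y,v(y))$ the \emph{coordinates attached to $y$}. For $x\in\Ob$ we call $p=P(x,y,u(x))$ the coordinates attached to $x$. By compactness these changes of variables and their inverses are uniformly Lipschitz, with uniformly bounded derivatives up to order three. By continuity the images of $\Ob$, respectively $\Osb$, are always convex. In particular both domains are Lipschitz. A \emph{segment with respect to $y$} is a curve $\{x_\theta\}_{\theta\in[0,1]}\subset\Ob$ which is affine in the coordinates attached to $y$. Segments $\{y_\theta\}$ with respect to $x$ are defined dually.

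\subsection{The A3w condition}
The next lemma comes from a differential inequality that is familiar in this subject; compare \cite{GK17} and \cite[Lemma 2.19]{R}. We need the constants to approach $1$ on short segments, so we give the proof.

\begin{lemma}\label{lem:conv}
Let $y,y'\in\Osb$, let $\{x_\theta\}$ be a segment with respect to $y$, and put $d=|x_1-x_0|$ and $\psi(\theta)=H(x_\theta,y)-H(x_\theta,y')$. For each $\theta\in[0,1]$ there are $\lambda_0,\lambda_1\in[e^{-Cd},e^{Cd}]$ with
\begin{equation}\label{ac}
\psi(\theta)\leq\lambda_0(1-\theta)\psi(0)+\lambda_1\theta\psi(1).
\end{equation}
Moreover
\begin{equation}\label{acd}
\psi'(0)\leq\psi(1)-\psi(0)+Cd\,(|\psi(0)|+|\psi(1)|).
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1. A differential inequality.} Put $\ell=g(\cdot,y,v(y))$ and
\begin{equation}\label{zeta}
\zeta(\theta)=g^*(x_\theta,y',\ell(x_\theta))-v(y').
\end{equation}
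Then $\psi=g(x_\theta,y',v(y'))-g(x_\theta,y',v(y')+\zeta)=\lambda\zeta$, where
\[ \lambda(\theta)=\int_0^1|g_z(x_\theta,y',v(y')+t\zeta(\theta))|\,dt\simeq1,\qquad |\zeta'|+|\lambda'|\leq Cd. \]
Differentiate twice the identity $(g_y+g_zq_\theta)(x_\theta,y,v(y))=0$, in which $q_\theta$ is affine. Differentiating $A(x,s,P(x,y,s))=g_{xx}(x,y,g^*)$ in $y$ shows $E_{kr}D_{p_k}A_{ij}=g_{x_ix_jy_r}+g_{x_ix_jz}Q_r$, so we obtain
\[ \ddot x_k=-D_{p_k}A_{ij}(x,\ell,D\ell)\dot x_i\dot x_j+2\frac{g_{xz}\cdot\dot x}{g_z}\dot x_k. \]
Fix $\theta_0$, let $m=g(\cdot,y',v(y')+\zeta(\theta_0))$, and put $j(\theta)=(m-\ell)(x_\theta)$. At $\theta_0$ we have $m=\ell$, and therefore
\[ j''=\big[A(x,\ell,Dm)-A(x,\ell,D\ell)-D_{p_k}A(x,\ell,D\ell)D_k(m-\ell)\big]\dot x\cdot\dot x+2\frac{g_{xz}\cdot\dot x}{g_z}j'. \]
Since $j'=D(m-\ell)\cdot\dot x$, Taylor's formula and \eqref{a3w} give $j''\geq-Cd|j'|$ at $\theta_0$. On the other hand $\ell(x_\theta)=g(x_\theta,y',v(y')+\zeta(\theta))$, so at $\theta_0$
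\[ j'=|g_z|\zeta',\qquad j''=|g_z|\zeta''-2(g_{xz}\cdot\dot x)\zeta'-g_{zz}(\zeta')^2, \]
with $g$ now evaluated at $(x_{\theta_0},y',v(y')+\zeta(\theta_0))$. Thus $\zeta''\geq-Cd|\zeta'|$ on $[0,1]$.

\textit{Step 2. Integration.} It follows that $e^{Cd\theta}\zeta'$ is nondecreasing where $\zeta'>0$, and that $e^{-Cd\theta}\zeta'$ is nondecreasing where $\zeta'<0$. So for $s\leq t$ there is $\rho\in[e^{-Cd},e^{Cd}]$ with $\zeta'(s)\leq\rho\zeta'(t)$. The mean value theorem then provides $\rho,\rho'$ in this interval with
\[ \zeta(\theta)\leq\frac{(1-\theta)\zeta(0)+\rho\theta\zeta(1)}{1-\theta+\rho\theta},\qquad \zeta'(0)\leq\rho'(\zeta(1)-\zeta(0)). \]
Substituting $\zeta=\psi/\lambda$ proves both claims.
\end{proof}

The dual statement needs some care, because the dual of \eqref{zeta} need not be defined when $H$ is large. We check this point in the appendix.

\begin{lemma}\label{lem:dual}
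There is $h_0>0$ with the following property. Let $x,x'\in\Ob$, and let $\{y_\theta\}$ be a segment with respect to $x$ whose endpoints lie in $S^*_{h_0}(x)$. Then \eqref{ac} and \eqref{acd} hold for $\psi(\theta)=H^*(x,y_\theta)-H^*(x',y_\theta)$ and $d=|y_1-y_0|$.
\end{lemma}

Rearranging \eqref{ac} so that every term is nonnegative gives
\begin{equation}\label{six}
H(x_\theta,y)+(1-\theta)H(x_0,y')+\theta H(x_1,y')\leq C\big[H(x_\theta,y')+(1-\theta)H(x_0,y)+\theta H(x_1,y)\big].
\end{equation}
In particular we may choose $y'$ with $H(x_\theta,y')=0$. Work in the coordinates attached to $y$, with origin at a point of $S_0(y)$. Using Carath\'eodory's theorem for the first inclusion, we obtain
\begin{equation}\label{sec}
\conv S_h(y)\subset S_{Ch}(y),\qquad \theta S_h(y)\subset S_{C\theta h}(y)\quad(0\leq\theta\leq1),\qquad |S_{2h}(y)|\leq C|S_h(y)|.
\end{equation}
The dual of \eqref{six} holds for the segments in Lemma \ref{lem:dual}, and the dual of \eqref{sec} holds for all small $h$. Since $H$ is Lipschitz, sections of height $h\leq1$ have measure at least $h^n/C$.

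\section{Strict convexity and its consequences}\label{sec:sc}

In this section we prove Theorem \ref{thm:main}(i). It follows from the next inequality, which is a global form of the engulfing property of sections.

\begin{theorem}\label{thm:four}
For all $x_0,x_1\in\Ob$ and $y_0,y_1\in\Osb$,
\begin{equation}\label{four}
H(x_0,y_1)\leq C\big[H(x_0,y_0)+H(x_1,y_0)+H(x_1,y_1)\big].
\end{equation}
\end{theorem}

The equation enters through the following lemma.

\begin{lemma}\label{lem:vol}
If $h>0$ is small and $H(x_0,y)\leq h$, then $|S_h(y)|\simeq|S_h^*(x_0)|$.
\end{lemma}

\begin{proof}
Consider the segments with respect to $y$ which join $x_0$ to points $x_1\in S_h(y)$. Their midpoints form a set $\omega$ with $|\omega|\simeq|S_h(y)|$. If $H(x_{1/2},y')=0$, then \eqref{six} gives $H(x_0,y')\leq Ch$. So $Yu$ maps almost all of $\omega$ into $S^*_{Ch}(x_0)$. By \eqref{push} and the dual of \eqref{sec}, $|\omega|\leq C|S^*_h(x_0)|$. The reverse inequality is the dual one.
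\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:four})]
Let $h>0$ bound the three terms on the right of \eqref{four}. Since $H$ is bounded we may assume $h$ is small. Let $\bar x$ be the midpoint of the segment with respect to $y_0$ from $x_0$ to $x_1$. By \eqref{sec}, $H(\bar x,y_0)\leq C_1h$ with $C_1\geq1$. Put $\omega=S^*_{C_1h}(\bar x)$. By \eqref{six},
\begin{equation}\label{onomega}
H(x_0,y)+H(x_1,y)\leq C_2h\qquad\text{for }y\in\omega,
\end{equation}
where we take $C_2\geq1$. Two applications of Lemma \ref{lem:vol} give $|\omega|\simeq|S_{C_1h}(y_0)|\simeq|S^*_{C_1h}(x_1)|$.

Now use the coordinates attached to $x_1$, and let $K=\conv S^*_{C_2h}(x_1)$. Then $K$ contains $\omega$ and $y_1$, and $K\subset S^*_{Ch}(x_1)$. Hence $|\omega|>n\tau|K|$ for some $\tau\in(0,1)$ depending only on the data. The subset $\tau y_1+(1-\tau)K$ of $K$ omits measure at most $n\tau|K|$, so it meets $\omega$. Thus there is $y_2\in K$ with $\bar y:=\tau y_1+(1-\tau)y_2\in\omega$. The dual of \eqref{six}, for the segment with respect to $x_1$ from $y_2$ to $y_1$, gives
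\[ \tau H(x_0,y_1)\leq C\big[H(x_0,\bar y)+H(x_1,y_2)+H(x_1,y_1)\big]. \]
By \eqref{onomega} the right hand side is at most $Ch$.
\end{proof}

The passage from engulfing to a H\"older estimate follows the idea of Forzani and Maldonado \cite{FM}.

\begin{lemma}\label{lem:holder}
There is $\sigma\in(0,1)$ such that whenever $H(x_0,y_0)=0$, $x\in\Ob$ and $y\in\Osb$,
\begin{equation}\label{strict}
|x-x_0|\leq CH(x,y_0)^\sigma,\qquad |y-y_0|\leq CH(x_0,y)^\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Let $\{x_\theta\}$ be a segment with respect to $y_0$ which starts at $x_0$ and has length at most $r_0$ in the attached coordinates. Choose $y'$ with $H(x_{1/2},y')=0$. By \eqref{ac} and \eqref{four},
\[ H(x_{1/2},y_0)+\tfrac{\lambda_0}{2}H(x_0,y')\leq\tfrac{\lambda_1}{2}H(x_1,y_0),\qquad H(x_{1/2},y_0)\leq CH(x_0,y'). \]
For $r_0$ small, $\lambda_0$ and $\lambda_1$ are close to $1$. So $H(x_{1/2},y_0)\leq2^{-1-\delta}H(x_1,y_0)$ for a fixed $\delta\in(0,1)$. By iteration $H(x_\theta,y_0)\leq C\theta^{1+\delta}$ for $\theta=2^{-j}$.

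Let $b=H(x_0,y)$ and $\psi(\theta)=H(x_\theta,y_0)-H(x_\theta,y)$. Then $\psi(0)=-b$ and $|\psi''|\leq C$, while \eqref{four} gives $|\psi(\theta)|\leq C(\theta^{1+\delta}+b)$ for $\theta=2^{-j}$. Hence $|\psi'(0)|\leq C(\theta^\delta+b/\theta)$. Optimising in $\theta$, with $\sigma=\delta/(1+\delta)$,
\[ \big|[g_x(x_0,y,v(y))-g_x(x_0,y_0,v(y_0))]\cdot\dot x_0\big|\leq Cb^\sigma. \]
As the segment varies, $\dot x_0$ covers a ball of fixed radius, by convexity of $\Ob$ in the attached coordinates. So the vector in brackets is $O(b^\sigma)$. It equals $P(x_0,y,u(x_0))-P(x_0,y_0,u(x_0))+O(b)$, and therefore $|y-y_0|\leq Cb^\sigma$. Only short segments were used, so Lemma \ref{lem:dual} allows the dual argument.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:main}(i))]
By \eqref{strict} the set $\{H=0\}$ is the graph of a bijection $T:\Ob\to\Osb$. Since $H(x_0,Tx)\leq C|x-x_0|$, it also shows $T\in C^\sigma$, and dually $T^{-1}\in C^\sigma$. The maximum in $u(x)=\max_{y\in\Osb}g(x,y,v(y))$ is attained only at $Tx$, and similarly for $v$. Hence $u$ and $v$ are differentiable, with
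\begin{equation}\label{grad}
Du(x)=P(x,y,u(x)),\qquad Dv(y)=Q(x,y,v(y)),\qquad y=Tx.
\end{equation}
So $u,v$ are $C^{1,\sigma}$ up to the boundary, $Yu=T$ in $\Omega$, and $u$ is strictly $g$-convex by \eqref{strict}.
\end{proof}

By invariance of domain, $T(\Omega)=\Omega^*$ and $T(\partial\Omega)=\partial\Omega^*$. We shall also need the usual upper bound for the volume of a section, in a form valid at the boundary.

\begin{lemma}\label{lem:upper}
For $y_0\in\Osb$ and small $h$ we have $|S_h(y_0)|\leq Ch^{n/2}$.
\end{lemma}

\begin{proof}
Use the coordinates $q$ attached to $y_0$. By John's lemma and \eqref{sec} there is an ellipsoid $\bar x+\mathcal E\subset S_{Ch}(y_0)$, with centre $\bar x$, such that $|\mathcal E|\simeq|S_h(y_0)|$. By Lemma \ref{lem:vol} this volume is comparable to $|S^*_{Ch}(\bar x)|$.

Let $y\in S^*_{Ch}(\bar x)$. By \eqref{four} the function $\psi=H(\cdot,y_0)-H(\cdot,y)$ is $O(h)$ on $\bar x+\mathcal E$. By \eqref{acd}, $D_q\psi(\bar x)\in Ch\,\mathcal E^\circ$, where $\mathcal E^\circ$ is the polar ellipsoid. Also
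\[ D_x\psi(\bar x)=P(\bar x,y,u(\bar x))-g_x(\bar x,y_0,v(y_0))+O(h), \]
and $\mathcal E^\circ$ contains a fixed ball. So, in the coordinates attached to $\bar x$, the set $S^*_{Ch}(\bar x)$ lies in an ellipsoid of volume at most $Ch^n/|\mathcal E|$. Thus $|\mathcal E|^2\leq Ch^n$.
\end{proof}

\section{Global regularity I: a monotonicity formula}\label{sec:mono}

For the rest of the paper $f$ and $f^*$ are continuous up to the boundary. The goal of this section is the following estimate.

\begin{theorem}\label{thm:round}
For every $\epsilon\in(0,1)$ there is $C_\epsilon$ such that, whenever $y_0=Tx_0$,
\begin{equation}\label{round}
\begin{aligned}
C_\epsilon^{-1}|x-x_0|^{2+\epsilon}&\leq H(x,y_0)\leq C_\epsilon|x-x_0|^{2-\epsilon}&&\text{on }\Ob,\\
C_\epsilon^{-1}|y-y_0|^{2+\epsilon}&\leq H(x_0,y)\leq C_\epsilon|y-y_0|^{2-\epsilon}&&\text{on }\Osb.
\end{aligned}
\end{equation}
Moreover $T,T^{-1},Du,Dv$ are $C^\beta$ up to the boundary for every $\beta<1$.
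\end{theorem}

Fix $x_0\in\Ob$ and $y_0=Tx_0$. Let $q$ and $p$ be the coordinates attached to $y_0$ and $x_0$. We translate them so that $x_0$ and $y_0$ are the origins, and multiply them by constants so that the densities of $f\,dx$ and $f^*dy$ equal $1$ there. The images $\Omega_q$ and $\Omega^*_p$ of the domains are convex. Put
\[ a=H(\cdot,y_0),\qquad b=\kappa H^*(x_0,\cdot),\qquad \kappa=|g_z(x_0,y_0,v(y_0))|. \]
We identify the two domains by $T$. Then $a$ and $b$ are functions on either domain, and $f\,dx$ and $f^*dy$ become a single measure $\pi$. The symbol $Da$ always means the gradient in $q$, and $Db$ the gradient in $p$.

\begin{lemma}\label{lem:radial}
We have $a\simeq b$. For small $h$, on the set where $\min\{a,b\}\leq h$,
\begin{equation}\label{radial}
q\cdot Da\geq a+b-Ch^{1+\sigma},\qquad p\cdot Db\geq a+b-Ch^{1+\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y=Tx$. Then $H(x,y_0)\simeq H(x_0,y)$ by \eqref{four}, which is the first claim. On the given set, \eqref{strict} gives $|x-x_0|+|y-y_0|\leq Ch^\sigma$. Hence $H=\kappa(1+O(h^\sigma))H^*$ at $(x,y_0)$ and at $(x_0,y)$.

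Take the segment with respect to $y_0$ that starts at $x$ and ends at $x_0$, and consider $\psi=H(\cdot,y_0)-H(\cdot,y)$ along it. Then $\psi(0)=a$ and $\psi(1)=-H(x_0,y)$. Also $\psi'(0)=-q\cdot Da$, because $D_xH(x,y)=0$ by \eqref{grad}. So \eqref{acd} gives the first inequality. The second follows in the same way from Lemma \ref{lem:dual}.
\end{proof}

Let $\phi(t)=\frac12(1-t)_+^2$ and $\chi(t)=-\phi'(t)=(1-t)_+$. Define
\[ M(h)=\int_{\Omega_q}\phi(a/h)\,dq+\int_{\Omega_p^*}\phi(b/h)\,dp,\qquad N(h)=\int_{\Omega_q}|q|^2\phi(a/h)\,dq, \]
and let $r(h)$ be the maximum of $|q|$ on $S_h=S_h(y_0)$. For small $h$,
\begin{equation}\label{MN}
M(h)\simeq|S_h|\simeq|\{b\leq h\}|,\qquad M(h)\leq Ch^{n/2},\qquad N(h)\simeq r(h)^2M(h).
\end{equation}
The first two claims follow from \eqref{sec} and Lemmas \ref{lem:vol} and \ref{lem:upper}. For the lower bound on $N$, take $q_1\in S_h$ with $|q_1|=r(h)$. By \eqref{sec}, for a fixed small $\theta$ the set $\theta(\frac34q_1+\frac14\conv S_h)$ lies in $S_{h/2}$. Its volume is comparable to $|S_h|$, and on it $|q|\geq\theta r(h)/2$.

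The next lemma says that $h^{-n/2}M(h)$ is almost nonincreasing, and that its rate of decrease controls the second moment $N$.

\begin{lemma}\label{lem:mono}
For each $\epsilon\in(0,\frac12)$ there are $h_\epsilon\in(0,1)$, independent of $x_0$, and a continuous function $\mathcal D\geq0$ on $(0,h_\epsilon]$ such that
\begin{equation}\label{mono}
\frac{2hM'}{M}\leq n-\mathcal D+C\epsilon,\qquad \frac{2hN'}{N}\geq n+2-C\big(\mathcal D+\sqrt{\mathcal D}\big).
\end{equation}
Here $C$ is independent of $\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{strict} and \eqref{radial} we can choose $h_\epsilon$ so that the following holds for $h\leq h_\epsilon$ on $\{\min\{a,b\}\leq h\}$: both densities are within $\epsilon$ of $1$, and
\[ R:=\frac{q\cdot Da-a-b}{h}+\epsilon\geq0,\qquad R^*:=\frac{p\cdot Db-a-b}{h}+\epsilon\geq0. \]
For $j=0,2$ apply the divergence theorem to the vector field $|q|^j\phi(a/h)q$. Since $h\partial_h[\phi(a/h)]=\chi(a/h)a/h$, we obtain
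\begin{multline}\label{div}
\Big(n+j-2h\frac{d}{dh}\Big)\int_{\Omega_q}|q|^j\phi(a/h)\,dq\\
=\int_{\partial\Omega_q}|q|^j\phi(a/h)\,q\cdot\gamma+\int_{\Omega_q}|q|^j\chi(a/h)\Big(R+\frac{b-a}{h}-\epsilon\Big)dq.
\end{multline}
By convexity $q\cdot\gamma\geq0$ on $\partial\Omega_q$. Therefore
\[ \mathcal R:=\int_{\partial\Omega_q}\phi(a/h)\,q\cdot\gamma+\int_{\Omega_q}\chi(a/h)R\,dq\geq0, \]
and the dual quantity $\mathcal R^*$ is also nonnegative. Because $\chi$ is nonincreasing,
\[ \Delta:=\big(\chi(a/h)-\chi(b/h)\big)\frac{b-a}{h}\geq0. \]
We define $\mathcal D=M^{-1}\big(\mathcal R+\mathcal R^*+\int\Delta\,d\pi\big)$.

Add \eqref{div} with $j=0$ to its dual. In the two terms containing $(b-a)/h$, replace $dq$ and $dp$ by $d\pi$. The error is $O(\epsilon M)$, since $|b-a|\leq Ch$ where these integrands are nonzero. The two terms then combine to give $\int\Delta\,d\pi$. Thus $nM-2hM'=\mathcal DM+O(\epsilon M)$, which proves the first inequality.

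For the second, note that $\chi(a/h)|b-a|/h\leq\Delta+\sqrt\Delta$. Indeed, if $a,b\leq h$ then $\Delta=(b-a)^2/h^2$, and if $a\leq h<b$ then the left side equals $\Delta$. So \eqref{div} with $j=2$ and the Cauchy--Schwarz inequality give
\[ (n+2)N-2hN'\leq r(h)^2\Big(\mathcal R+2\int_{S_h}(\Delta+\sqrt\Delta)\,d\pi\Big)\leq Cr(h)^2M\big(\mathcal D+\sqrt{\mathcal D}\big). \]
We conclude by \eqref{MN}.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:round})]
Integrate the first inequality in \eqref{mono}. Since $M(h)\leq Ch^{n/2}$ and $M(h_\epsilon)\geq h_\epsilon^n/C$,
\[ \int_h^{h_\epsilon}\mathcal D(t)\frac{dt}{t}\leq C_\epsilon+C\epsilon\log\frac1h. \]
Using $\sqrt{\mathcal D}\leq\sqrt\epsilon+\mathcal D/\sqrt\epsilon$, the two inequalities in \eqref{mono} imply
\[ h\frac{d}{dh}\log\frac NM\geq1-C\sqrt\epsilon-\frac{C}{\sqrt\epsilon}\mathcal D. \]
Integrating this from $h$ to $h_\epsilon$ and using \eqref{MN}, we get $r(h)^2\leq C_\epsilon h^{1-C\sqrt\epsilon}$. As $\epsilon$ is arbitrary, this and its dual are the lower bounds in \eqref{round}.

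Let $y=Tx$. The sum $H(x,y_0)+H(x_0,y)$ is the increment of $g(\cdot,y,v(y))-g(\cdot,y_0,v(y_0))$ from $x_0$ to $x$. Hence
\[ H(x,y_0)+H(x_0,y)\leq C|x-x_0||y-y_0|. \]
Together with the lower bounds this gives $|y-y_0|^{1+\epsilon}\leq C_\epsilon|x-x_0|$ and its dual, and then the upper bounds in \eqref{round}. The claim for $Du$ and $Dv$ follows from \eqref{grad}.
\end{proof}

\section{Global regularity II: blow-ups and $W^{2,p}$ estimates}\label{sec:blow}

\subsection{Classification of blow-ups}
We now regard $c(x,y)=g(x,y,v(y))$ as a cost function, so that $H=u-c$. By Theorem \ref{thm:round} its mixed derivative $c_{xy}=g_{xy}+g_{xz}\otimes Dv$ is $C^\beta$ for every $\beta<1$. By \eqref{grad}, $c_{xy}=E$ on the graph of $T$.

Write $d(x)=\dist(x,\partial\Omega)$. We blow up at a point $x_0$ and a height $h$ in two situations, with $y_0=Tx_0$ in both.
\begin{enumerate}
\item[(I)] $x_0\in\Omega$ and $h\leq d(x_0)^3$. We translate $x_0$ and $y_0$ to the origin and put $D=\R^n$. Here $\alpha\in(0,1)$ is arbitrary.
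\item[(B)] $x_0\in\partial\Omega$ and both boundaries are $C^{1,\alpha}$. We flatten each boundary by a rigid motion followed by a map $(x',x_n)\mapsto(x',x_n-\rho(x'))$, sending $x_0$ and $y_0$ to the origin. We put $D=\{x_n\geq0\}$.
\end{enumerate}
Let $D_r=D\cap B_r(0)$. In both situations the charts preserve volume, \eqref{round} remains valid, $c_{xy}\in C^\alpha$, and $c_{xy}(0,0)$ is uniformly invertible. For small $h$ both closed domains agree with $D$ in the ball of radius $h^{2/5}$. In (I) this last fact uses $T^{-1}\in C^\beta$.

A \emph{rescaling} is a pair of matrices $\Theta,\Theta^*$ with $\Theta^Tc_{xy}(0,0)\Theta^*=hI$. It defines
\begin{gather*}
\tilde T=(\Theta^*)^{-1}T\Theta,\qquad \tilde a(x)=h^{-1}H(\Theta x,0),\qquad \tilde b(y)=h^{-1}H(0,\Theta^*y),\\
\tilde c(x,y)=h^{-1}\big[c(\Theta x,\Theta^*y)-c(\Theta x,0)-c(0,\Theta^*y)+c(0,0)\big].
\end{gather*}
Since $\tilde a(x)+\tilde b(y)-\tilde c(x,y)=h^{-1}H(\Theta x,\Theta^*y)$, we have
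\begin{equation}\label{support}
\tilde a(x')-\tilde a(x)\geq\tilde c(x',\tilde Tx)-\tilde c(x,\tilde Tx).
\end{equation}
For a suitable constant $\lambda>0$, the map $\tilde T$ pushes the density $\tilde f=\lambda f(\Theta\,\cdot)/f(0)$ to $\tilde f^*=f^*(\Theta^*\cdot)/f^*(0)$.

\begin{lemma}\label{lem:blow}
Consider a sequence of solutions with the same data, of points $x_0$, and of heights $h\to0$, all in situation (I) or all in situation (B). Along a subsequence there are rescalings with the following properties.
\begin{enumerate}
\item The matrices $\Theta,\Theta^*$ preserve $D$ and have singular values $h^{1/2+o(1)}$.
\item $\tilde T\to\id$ and $\tilde a\to|x|^2/2$ locally uniformly on $D$, and $D_1\subset\{\tilde a\leq1\}\subset D_2$.
\item $\tilde c_{xy}\to I$ in $C^\alpha_{\rm loc}(D\times D)$, and $\tilde f,\tilde f^*\to1$ locally uniformly on $D$. If $f,f^*$ are $C^\alpha$, the densities converge in $C^\alpha_{\rm loc}(D)$.
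\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1. Normalisation.} By John's lemma choose $\Theta$ so that the convex hull of $\pm\{\tilde a\leq1\}$ lies between $B_1$ and $\overline B_{\sqrt n}$. By \eqref{round} the singular values of $\Theta$, and hence of $\Theta^*$, are $h^{1/2+o(1)}$. After a rotation $\Theta$ preserves $D$. The set $\tilde D^*=(\Theta^*)^{-1}D$ is $\R^n$ in (I), and is a half-space $\{y\cdot\nu\geq0\}$ with $|\nu|=1$ in (B).

For $|x|,|y|\leq h^{-\alpha/10}$ we have
\[ \tilde c_{xy}(0,0)=I,\qquad[\tilde c_{xy}]_{C^\alpha}\leq h^{\alpha/2+o(1)},\qquad \tilde c(x,0)=\tilde c(0,y)=0. \]
So $\tilde c-x\cdot y\to0$ in $C^1$ uniformly on this region. Below we only use points at which one of $|x|,|y|,\tilde a,\tilde b$ is bounded, and their images under $\tilde T^{\pm1}$. By Theorem \ref{thm:round} these have norm at most $h^{-o(1)}$, so they lie in the region.

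\textit{Step 2. Local bounds.} By \eqref{four}, $|\tilde c|\leq C(\tilde a+\tilde b)$ and $\tilde a\simeq\tilde b\circ\tilde T$. Thus
\begin{equation}\label{polar}
|x\cdot y|\leq C(\tilde a(x)+\tilde b(y))+o(1).
\end{equation}
Taking the supremum over $\{\tilde a\leq1\}$ gives $|y|\leq C(1+\tilde b(y))$.

Fix a small $c_0>0$ and suppose $y=\tilde Tx$ satisfies $\tilde b(y)=c_0$. Then $\tilde a(x)\leq1$, so $|x|\leq\sqrt n$. Also $x\cdot y=\tilde a(x)+\tilde b(y)+o(1)\geq c_0/2$, so $|y|\geq c_0/(2\sqrt n)$. By connectedness, $\tilde b<c_0$ on $\tilde D^*\cap B_{c_0/(2\sqrt n)}$. Using these points in \eqref{polar}, we get
\begin{equation}\label{coercive}
|x|\leq C(1+\tilde a(x)).
\end{equation}
Now $D\tilde a(x)=\tilde c_x(x,\tilde Tx)=\tilde Tx+o(1)$, and $|\tilde Tx|\leq C(1+\tilde b(\tilde Tx))\leq C(1+\tilde a(x))$. By Gronwall's inequality along rays, $\tilde a$, $D\tilde a$ and $\tilde T$ are locally uniformly bounded. The same argument with \eqref{coercive} applies to $\tilde b$ and $\tilde T^{-1}$. Since $\tilde f/\lambda$ and $\tilde f^*$ tend to $1$ locally uniformly, these bounds also show $\lambda\simeq1$.

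\textit{Step 3. The limit.} Pass to a subsequence along which $\lambda\to\lambda_\infty$, $\tilde D^*\to D^*_\infty$, and $\tilde a\to a_\infty$ locally uniformly. By \eqref{support}, if $x_j\to x$ and $\tilde Tx_j\to y$ along the sequence, then
\begin{equation}\label{subgrad}
y\in D^*_\infty,\qquad a_\infty(x')\geq a_\infty(x)+y\cdot(x'-x)\quad\text{for all }x'\in D.
\end{equation}
So $a_\infty$ is convex and $\tilde T\to Da_\infty$ almost everywhere. By dominated convergence and the local bound on $\tilde T^{-1}$, the map $Da_\infty$ pushes $\lambda_\infty\,dx$ on $D$ to $dy$ on $D^*_\infty$.

In situation (B) let $\nu_\infty=\lim\nu$, so that $\nu_\infty\cdot Da_\infty\geq0$. If $\nu_\infty\cdot e_n\leq0$, then the ray $\{-t\nu_\infty;t\geq0\}$ lies in $D$ and $a_\infty$ is nonincreasing along it. This contradicts \eqref{coercive}, so $\nu_\infty\cdot e_n>0$. Let $B$ be the matrix with columns $e_1,\dots,e_{n-1},\nu$, and replace $(\Theta,\Theta^*)$ by $(\Theta B,\Theta^*B^{-T})$. The matrices $B$ converge to an invertible limit, and after this change $\tilde D^*=D$. Then $a_\infty$ is nondecreasing in $x_n$, so its even extension in $x_n$ is convex. (Reflection is used in the same way in \cite{C96,CF}.)

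In both situations we now have a convex function on $\R^n$ whose gradient pushes a constant multiple of Lebesgue measure to Lebesgue measure. The slopes of supporting planes that touch at more than one point form a null set. Hence $\det D^2a_\infty$ is a positive constant in the Aleksandrov sense. By the J\"orgens--Calabi--Pogorelov theorem \cite[\S4.3]{F}, every such entire convex function is a quadratic polynomial. As $a_\infty\geq0=a_\infty(0)$, we have $a_\infty=\frac12x\cdot Gx$ with $G>0$. In (B), evenness shows that $e_n$ is an eigenvector of $G$.

Make one more change of rescaling, with $B=G^{-1/2}$. Then $a_\infty=|x|^2/2$ and so $\lambda_\infty=1$. Taking $x'=y$ in \eqref{subgrad} gives $y=x$, so $\tilde T\to\id$ locally uniformly. The sets $\{\tilde a\leq1\}$ are uniformly bounded, so they eventually lie between $D_1$ and $D_2$. Finally, the convergence of the H\"older seminorms follows from the size of the singular values.
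\end{proof}

\subsection{The $W^{2,p}$ estimate}
The function $u$ is locally semiconvex and is touched from below by its supports. Hence
\[ W=D^2u-g_{xx}(x,Tx,v(Tx))\,dx \]
is a nonnegative matrix valued measure on $\Omega$. We must show that $\mu=\tr W$ has a density in $L^p$. We first show that $\mu$ is nearly constant on small interior sections. Write $S(x,h)=S_h(Tx)$ and $m(x,h)=\mu(S(x,h))/|S(x,h)|$.

\begin{lemma}\label{lem:osc}
For each $\eta>0$ there is $h_\eta>0$ such that if $h\leq\min\{h_\eta,d(x_0)^3\}$, then $S=S(x_0,h)\subset\Omega$ and $m=m(x_0,h)$ satisfy
\[ m\leq h^{-\eta},\qquad |\mu-m\,dx|(S)\leq\eta m|S|. \]
\end{lemma}

\begin{proof}
Arguing by contradiction, it suffices to verify the claim eventually along the subsequence given by Lemma \ref{lem:blow} in situation (I). In the rescaled variables $h^{-1}\Theta^TW\Theta$ becomes
\[ \tilde W=D^2\tilde a-\tilde c_{xx}(x,\tilde Tx)\,dx. \]
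On $B_3$ we have $|\tilde c_{xx}(x,\tilde Tx)|\leq Ch^{-1}\|\Theta\|^2\|\Theta^*\|\to0$. So $\tilde W\to I\,dx$ in the sense of distributions.

By Aleksandrov's theorem $Du$, and hence $T$, is differentiable almost everywhere. Differentiating \eqref{grad} shows that the absolutely continuous part of $\tilde W$ has density $\tilde c_{xy}D\tilde T$. Comparing the volume of a small ball with that of its image gives $|\det D\tilde T|\geq\tilde f/\tilde f^*(\tilde T)$. So the eigenvalues $t_i\geq0$ of this density satisfy $\prod t_i\geq1-o(1)$.

Let $\tilde W^s\geq0$ be the singular part, and let $0\leq\zeta\in C_c^\infty(B_3)$ equal $1$ on $B_2$. Then
\[ \int\zeta\,d(\tr\tilde W^s)+\int\zeta\sum_i(t_i-1-\log t_i)\,dx\leq\int\zeta\,d(\tr\tilde W)-n\int\zeta\,dx+o(1)\to0. \]
The function $\varphi(t)=t-1-\log t$ is nonnegative and satisfies $|t-1|\leq C(\varphi+\sqrt\varphi)$. Hence $|\tilde W-I\,dx|(B_2)\to0$.

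Finally, $\mu$ corresponds to $\tr(B\tilde W)$, where $B=h\Theta^{-1}\Theta^{-T}$ is positive definite and $\tr B=h^{o(1)}$. Therefore $|\mu-\tr B\,dx|(S)=o(1)\tr B\,|S|$, and in particular $m=(1+o(1))\tr B$.
\end{proof}

The rest of the proof is a covering argument of Gurov--Reshetnyak type, in the spirit of \cite{C90,S}.

\begin{proof}[Proof (Theorem \ref{thm:main}(ii))]
\textit{Step 1. Two preliminary facts.} By \eqref{four} there is $\Lambda\geq1$ such that $S(x',h')\subset S(x,\Lambda h)$ whenever $h'\leq2h$ and $S(x',h')$ meets $S(x,h)$. So Vitali's argument applies to sections. Given a family $S(x,h_x)$ with bounded heights, there is a countable subfamily $S_i=S(x_i,h_i)$ which covers all the centres $x$, and for which the sets $S_i'=S(x_i,h_i/\Lambda)$ are disjoint. By \eqref{sec}, $|S_i|\leq C|S_i'|$.

Next, suppose $B_{2r}(x)\subset\Omega$. Testing $\mu$ against a cutoff function and using $Du\in C^{1/2}$ gives $\mu(B_r(x))\leq Cr^{n-1/2}$. The layer $\{2r\leq d\leq4r\}$ is covered by $Cr^{1-n}$ such balls. Summing over dyadic layers,
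\begin{equation}\label{strip}
\mu(\{d<t\})\leq Ct^{1/2},\qquad\mu(\Omega)\leq C.
\end{equation}

\textit{Step 2. Decay of the distribution function.} Put $\Phi(s)=(\mu-s\,dx)^+(\Omega)$. Fix a small $\eta$. For large $s$ let $h_*=s^{-1/\eta}$ and $\Omega'=\{d\geq h_*^{1/3}\}$. By Lemma \ref{lem:osc}, $m(x,h_*)\leq s$ on $\Omega'$.

Call $x\in\Omega'$ \emph{bad} if $m(x,2^{-j}h_*)>s$ for some $j$. For the least such $j$ put $h_x=2^{1-j}h_*$. By \eqref{sec}, $c_1s\leq m(x,h_x)\leq s$, with $c_1>0$ independent of $\eta$. Cover the bad points by sections $S_i$ as in Step 1.

A compact set $\omega\subset\Omega'\setminus\bigcup S_i$ contains no bad points. Covering it as in Step 1 by sections of height $2^{-j}h_*$, and letting $j\to\infty$, gives $\mu(\omega)\leq C_1s|\omega|$ with $C_1\geq1$. So $(\mu-C_1s\,dx)^+$ vanishes on $\Omega'\setminus\bigcup S_i$. On the selected sections, Lemma \ref{lem:osc} gives, for small $\eta$,
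\[ (\mu-C_1s\,dx)^+(S_i)\leq\eta s|S_i|,\qquad \big(\mu-\tfrac{c_1s}{2}dx\big)^+(S_i')\geq\tfrac{c_1s}{2}|S_i'|-\eta s|S_i|\geq\tfrac{c_1s}{4}|S_i'|. \]
Summing over $i$, and using \eqref{strip} outside $\Omega'$, we obtain
\[ \Phi(C_1s)\leq C\eta\,\Phi(c_1s/2)+Cs^{-1/(6\eta)}. \]
The constants $C,C_1,c_1$ are independent of $\eta$. Given $p$, choose $\eta$ so small that $C\eta(2C_1/c_1)^{p+1}\leq\frac12$ and $1/(6\eta)\geq p+1$. Iteration gives $\Phi(s)\leq C_ps^{-p-1}$. Hence $\mu$ has no singular part and its density belongs to $L^p(\Omega)$. Since $W\geq0$, we conclude $D^2u\in L^p(\Omega)$.
\end{proof}

\section{Global regularity III: Schauder estimates}\label{sec:schauder}

Flattening $C^{1,\alpha}$ boundaries leaves us with a cost for which the only available second derivative is $c_{xy}\in C^\alpha$. We prove an $\epsilon$-regularity theorem in this generality. It is modelled on the harmonic approximation method of Goldman and Otto \cite{GO}. That method was extended to general costs in the interior in \cite{OPR}, and to the boundary for the quadratic cost in \cite{MO}; see also \cite{CF}. Throughout, $D$ is $\R^n$ or $\{x_n\geq0\}$. An \emph{embedding} is a continuous injective map into $D$ which is open for the relative topology.

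\begin{theorem}\label{thm:eps}
There is $\eta_0=\eta_0(n,\alpha)>0$ with the following property. Let $T:D_2\to D$ be an embedding with $\int_{T(\omega)}f^*=\int_\omega f$ for all Borel $\omega\subset D_2$. Let $a\in C^1(D_2)$ and $c\in C^1(D_3\times D_3)$ satisfy
\[ a(x')-a(x)\geq c(x',Tx)-c(x,Tx)\qquad\text{for }x,x'\in D_2. \]
Assume that
\[ \|T-\id\|_{L^\infty(D_2)}+\|c_{xy}-I\|_{C^\alpha(D_3\times D_3)}+\|f-1\|_{C^\alpha(D_2)}+\|f^*-1\|_{C^\alpha(D_3)}\leq\eta_0. \]
Then $\|T\|_{C^{1,\alpha}(D_{1/4})}\leq C(n,\alpha)$.
\end{theorem}

The proof iterates the following lemma.

\begin{lemma}\label{lem:step}
There is $C_0=C_0(n)$ such that for each $\theta\in(0,\frac1{12}]$ there is $\eta>0$ with the following property. Let $G$ be symmetric with $\frac12I\leq G\leq2I$, let $0<\delta\leq\eta$, and let $\epsilon\leq\eta\delta$. Suppose that an embedding $F:D_1\to D$ and a function $a\in C^1(D_1)$ satisfy $\|F-\id\|_{L^2(D_1)}\leq\delta$ and
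\begin{align}
a(x')-a(x)&\geq GF(x)\cdot(x'-x)-\epsilon|x'-x|&&\text{for }x,x'\in D_1,\label{Fa}\\
\big||F(\omega)|-|\omega|\big|&\leq\epsilon|\omega|&&\text{for Borel }\omega\subset D_1.\label{Fb}
\end{align}
Then $|F-\id|\leq\theta$ on $D_\theta$. Moreover there is an affine map $L$ such that $L(D)=D$, $\det DL=1$, $G\,DL$ is symmetric, and
\[ |DL-I|\leq C_0\delta,\qquad\|F-L\|_{L^2(D_\theta)}\leq C_0\theta^{n/2+2}\delta. \]
\end{lemma}

\begin{proof}
Take any sequence of such objects with $\delta\to0$, $\epsilon/\delta\to0$ and $G\to G_\infty$. It suffices to show that the conclusion eventually holds along a subsequence, with $C_0$ depending only on $n$. We suppress the index and assume $F\to\id$ almost everywhere.

\textit{Step 1. Uniform convergence.} By \eqref{Fa}, $G(F(x)-F(x'))\cdot(x-x')\geq-2\epsilon|x-x'|$. Suppose there are points $x_j\to x$ in $\overline{D_{3/4}}$ with $F(x_j)-x_j=\rho_j\xi_j$, where $|\xi_j|=1$, $\xi_j\to\xi$ and $\rho_j\to\rho\in(0,\infty]$. Dividing by $\rho_j$ and passing to the limit gives
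\[ G_\infty\big(\xi+\rho^{-1}(x-x')\big)\cdot(x-x')\geq0 \]
for almost every $x'\in D_1$, and hence for all of them. Since $D$ is convex and $F(x_j)\in D$, we may take $x'=x+t\xi$ with $t>0$ small. This is a contradiction, so $F\to\id$ uniformly on $\overline{D_{3/4}}$.

Consequently $F(D_{3/4})\cap D_{1/2}$ is nonempty, open and closed in $D_{1/2}$, so $F(D_{3/4})\supset D_{1/2}$. By \eqref{Fb}, for bounded Borel $\varphi$ vanishing outside $D_{1/2}$,
\begin{equation}\label{cov}
\Big|\int_{D_1}(\varphi\circ F-\varphi)\Big|\leq2\epsilon\int_{D_1}|\varphi|.
\end{equation}

\textit{Step 2. The linear problem.} By \eqref{Fa}, $|Da-GF|\leq\epsilon$. After adding constants to $a$ and passing to a subsequence, $\delta^{-1}(a-\frac12x\cdot Gx)$ converges to some $w$, weakly in $H^1(D_1)$ and strongly in $L^2(D_1)$. Here $\|w\|_{H^1}\leq C(n)$, and $\delta^{-1}(F-\id)\rightharpoonup G_\infty^{-1}Dw$. For $\varphi\in C_c^\infty(B_{1/2})$, Taylor's formula and \eqref{cov} give
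\[ \int_{D_1}D\varphi\cdot(F-\id)=O(\delta^2+\epsilon),\qquad\text{and so}\qquad\int_{D_1}G_\infty^{-1}Dw\cdot D\varphi=0. \]
Thus $w$ solves a constant coefficient elliptic equation with zero conormal derivative on $\partial D$. In particular $\|w\|_{C^3(D_{1/4})}\leq C(n)$.

Let $\Pi_\infty$ be the second order Taylor polynomial of $w$ at $0$. With $G=G_\infty$ it satisfies
\[ \divg(G^{-1}D\Pi)=0,\qquad e_n\cdot G^{-1}D\Pi=0\quad\text{on }\partial D. \]
These are independent linear conditions on a quadratic polynomial $\Pi$, depending continuously on $G$. So along the sequence we may choose solutions $\Pi\to\Pi_\infty$. Define
\[ \Psi=t\big(\tfrac12x\cdot Gx+\delta\Pi\big),\qquad L=G^{-1}D\Psi, \]
where $t>0$ is chosen so that $\det DL=1$. The first condition on $\Pi$ gives $t=1+O(\delta^2)$, and the second gives $L(D)=D$. Clearly $G\,DL$ is symmetric and $|DL-I|\leq C(n)\delta$. The function $\psi=a-\Psi$ satisfies
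\begin{equation}\label{psi}
\|\psi\|_{L^2(D_{3\theta})}\leq\big(C(n)\theta^{n/2+3}+o(1)\big)\delta,\qquad\sup_{D_{3\theta}}|\psi|\to0.
\end{equation}
The second claim holds because $D\psi\to0$ uniformly, by Step 1.

\textit{Step 3. A Caccioppoli inequality.} Let $\hat F=L^{-1}\circ F$ and $e=|\hat F-\id|$, so that $\|e\|_{L^2(D_1)}\leq C\delta$. Take $x'=\hat F(x)$ in \eqref{Fa}. Since $GF(x)=D\Psi(x')$, for $x\in D_{2\theta}$ we get
\[ \psi(\hat F(x))-\psi(x)\geq\tfrac12D^2\Psi\,(x'-x)\cdot(x'-x)-\epsilon e\geq\tfrac18e^2-C\epsilon^2. \]
Let $\zeta$ be a cutoff function supported in $B_{2\theta}$, equal to $1$ on $B_\theta$, with $|D\zeta|\leq2/\theta$. Then
\[ \frac18\int\zeta^2e^2\leq\int(\zeta^2-\zeta^2\circ\hat F)\,\psi\circ\hat F+\int\big[(\zeta^2\psi)\circ\hat F-\zeta^2\psi\big]+C\epsilon^2. \]
By Step 1 and injectivity, the integrands vanish unless both $x$ and $\hat F(x)$ lie in $D_{3\theta}$. Since $L$ preserves $D$ and volume, \eqref{cov} holds for $\hat F$ when $\varphi$ vanishes outside $D_{3\theta}$. Hence the second integral is $o(\delta^2)$. In the first we use $|\zeta^2-\zeta^2\circ\hat F|\leq4\zeta e/\theta+4e^2/\theta^2$. With \eqref{psi} this gives
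\[ \frac18\|\zeta e\|^2_{L^2}\leq\frac{8}{\theta}\|\zeta e\|_{L^2}\|\psi\|_{L^2(D_{3\theta})}+o(\delta^2). \]
Therefore $\|e\|_{L^2(D_\theta)}\leq(C(n)\theta^{n/2+2}+o(1))\delta$. As $|F-L|\leq2e$, the proof is complete.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:eps})]
Fix $\theta\leq\frac1{12}$ with $4C_0\theta\leq\theta^\alpha$, and let $\eta$ be given by Lemma \ref{lem:step}. In this proof constants depend only on $n$ and $\alpha$.

For $x_0\in D_{1/2}$ write $y_0=Tx_0$ and $E_{x_0}=c_{xy}(x_0,y_0)$. We say an affine map $L$ is \emph{adapted} to $x_0$ if $E_{x_0}DL$ is symmetric, $\det DL=f(x_0)/f^*(y_0)$, and, in case $x_0\in\partial D$, also $L(D)=D$.

\textit{Step 1. Iteration.} Let $r\leq1$, and suppose that $x_0\in\partial D$ or $B_r(x_0)\subset D$. Assume $L$ is adapted to $x_0$, $|DL-I|\leq\frac1{10}$, and
\begin{equation}\label{ind}
\|T-L\|_{L^2(D\cap B_r(x_0))}\leq\kappa r^{n/2+1+\alpha},\qquad\sup_{D\cap B_r(x_0)}|T-y_0|\leq16r/\theta.
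\end{equation}
With $X=x_0+rx$, define
\[ F(x)=\frac{L^{-1}TX-x_0}{r},\qquad \hat a(x)=\frac{a(X)-c(X,y_0)-E_{x_0}(Lx_0-y_0)\cdot X}{r^2},\qquad G=E_{x_0}DL. \]
When $B_r(x_0)\subset D$ we regard $F$ as an embedding of $B_1$ in $\R^n$. For $X,X'\in D\cap B_r(x_0)$ and $y=TX$, integrating $c_{xy}$ gives
\[ c(X',y)-c(X,y)=c(X',y_0)-c(X,y_0)+E_{x_0}(y-y_0)\cdot(X'-X)+O(\eta_0r^{1+\alpha}|X'-X|). \]
So $\hat a$ and $F$ satisfy \eqref{Fa} with $\epsilon=C\eta_0r^\alpha$. The condition on $\det DL$ gives \eqref{Fb}. Also $\|F-\id\|_{L^2}\leq\delta:=2\kappa r^\alpha$.

If $\kappa$ and $\eta_0/\kappa$ are small, Lemma \ref{lem:step} applies and gives an affine map $\hat L$. Define $L'(x_0+rx)=L(x_0+r\hat Lx)$. Then $L'$ is adapted to $x_0$, $|DL'-DL|\leq C\kappa r^\alpha$, and by the choice of $\theta$
\[ \|T-L'\|_{L^2(D\cap B_{\theta r}(x_0))}\leq\kappa(\theta r)^{n/2+1+\alpha},\qquad\sup_{D\cap B_{\theta r}(x_0)}|T-y_0|\leq4\theta r. \]
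The changes in $DL$ sum to at most $C\kappa$. So if initially $|DL-I|\leq\frac1{20}$, then \eqref{ind} holds at every radius $\theta^jr$ with some adapted map.

\textit{Step 2. Starting the iteration.} Suppose first that $x_0\in\partial D$ or $D=\R^n$. Let $G^{-1}$ be the symmetric matrix with last column $E_{x_0}^{-T}e_n$ and upper left block $I_{n-1}$. Put $Lx=x_0+tE_{x_0}^{-1}G(x-x_0)$, with $t>0$ fixed by the determinant condition. Then $DL^Te_n=te_n$, so $L$ is adapted to $x_0$, and $|DL-I|\leq C\eta_0$. For small $\eta_0$, Step 1 applies with $r=1$ and $\kappa=\sqrt{\eta_0}$.

Now let $D$ be the half-space, and let $x_0\in D_{1/4}$ lie at distance $d>0$ from its projection $\bar x$ on $\partial D$. Choose $r=\theta^j$ with $\theta r<2d\leq r$, and let $\bar L$ be the map just obtained at $\bar x$ and radius $r$. We have $|T-T\bar x|\leq4r$ on $D\cap B_r(\bar x)$, which contains $B_d(x_0)$. Define $L$ by
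\[ Lx_0=\bar Lx_0,\qquad DL=tE_{x_0}^{-1}E_{\bar x}D\bar L, \]
with $t$ again fixed by the determinant condition. Then $L$ is adapted to $x_0$ and $|DL-D\bar L|\leq C\eta_0r^\alpha$. So \eqref{ind} holds at $x_0$ and radius $d$ with $\kappa=C\sqrt{\eta_0}$, and Step 1 applies again.

For radii larger than $d$ we use the approximations at $\bar x$. Altogether, for every $x_0\in D_{1/4}$ and $r\leq\frac14$ there is an affine $L$ with $\|T-L\|_{L^2(D\cap B_r(x_0))}\leq Cr^{n/2+1+\alpha}$. Campanato's characterisation of $C^{1,\alpha}$ completes the proof.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:main}(iii))]
\textit{Step 1. The case $k=0$.} By Lemma \ref{lem:blow} and \eqref{support} there is $h_1>0$, depending only on the data and $\alpha$, with the following property. Whenever $h\leq h_1$ in situation (I) or (B), some rescaling with singular values in $[h,1]$ satisfies the hypotheses of Theorem \ref{thm:eps}.

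Apply this in (B) with $h=h_1$. Since the charts are $C^{1,\alpha}$, we obtain a $C^{1,\alpha}$ bound for $T$ on $\Ob\cap B_\rho(x_0)$ for every $x_0\in\partial\Omega$, with $\rho>0$ fixed. At points with $d(x_0)\geq\rho/2$, apply it in (I) with $h=\min\{h_1,(\rho/2)^3\}$. Thus $T\in C^{1,\alpha}(\Ob)$, and $u\in C^{2,\alpha}(\Ob)$ by \eqref{grad}.

Now $|\det DT|=f/f^*(T)$, so $T$ is a diffeomorphism. Differentiating \eqref{grad} gives $W=E\,DT$, where $E$ is evaluated at $(x,Tx,g^*(x,Tx,u(x)))$. Hence $W$ is uniformly positive definite.

\textit{Step 2. Higher regularity.} Suppose $1\leq m\leq k$ and $T\in C^{m,\alpha}(\Ob)$. We show $T\in C^{m+1,\alpha}(\Ob)$. As functions of $x$, we have $E\in C^{m,\alpha}(\Ob)$ and $W\in C^{m-1,\alpha}(\Ob)$. Interior difference quotients in the equation $\det W=|\det E|f/f^*(T)$ give $T\in C^2(\Omega)$.

Differentiate $\log|\det DT|=\log(f/f^*(T))$ and the symmetry relation $E_{il}T^l_s=E_{sl}T^l_i$, where subscripts on $T$ denote derivatives. Combining the results gives
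\[ E_{sl}W^{ij}T^l_{ij}=D_s\log\frac{f}{f^*(T)}-W^{ij}\big(D_jE_{sl}\,T^l_i-D_jE_{il}\,T^l_s\big). \]
Therefore $W^{ij}T^l_{ij}\in C^{m-1,\alpha}(\Ob)$ for each $l$.

Let $\rho^*$ be a $C^{k+1,\alpha}$ defining function for $\Omega^*$, negative inside, and put $\varphi=\rho^*\circ T$. Then $W^{ij}\varphi_{ij}\in C^{m-1,\alpha}(\Ob)$ and $\varphi=0$ on $\partial\Omega$. The Schauder theory for the Dirichlet problem \cite[Theorem 6.19]{GT} gives $\varphi\in C^{m+1,\alpha}(\Ob)$.

The vector field $\beta=E^{-T}D\rho^*(T)\in C^{m,\alpha}(\Ob)$ satisfies $W\beta=D\varphi$. Hence
\[ \beta\cdot\gamma=|D\varphi|W^{ij}\gamma_i\gamma_j>0\quad\text{on }\partial\Omega,\qquad \beta\cdot DT^l=(E^{-1}D\varphi)_l\in C^{m,\alpha}(\Ob). \]
So $T^l\in C^2(\Omega)\cap C^1(\Ob)$ solves a linear oblique problem with interior operator $W^{ij}D_{ij}$ and boundary operator $\beta\cdot D+1$. The interior coefficients and data are $C^{m-1,\alpha}$, those on the boundary are $C^{m,\alpha}$, and the domain is $C^{m+1,\alpha}$. Such a problem has a solution in $C^{m+1,\alpha}(\Ob)$, by \cite[Theorem 6.31]{GT} and \cite{ADN}. By the maximum principle that solution is $T^l$.

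By induction $T\in C^{k+1,\alpha}(\Ob)$, and \eqref{grad} gives $u\in C^{k+2,\alpha}(\Ob)$.
\end{proof}

\appendix
\section{Omitted proof}

\begin{proof}[Proof (Lemma \ref{lem:dual})]
The proof of Lemma \ref{lem:conv} applies to $g^*$ as soon as the dual of \eqref{zeta},
\[ \theta\mapsto g\big(x',y_\theta,v(y_\theta)-H^*(x,y_\theta)\big)-u(x'), \]
is defined. Since $(x',y_\theta,v(y_\theta))\in\Gamma_0$, this is the case when $H^*(x,y_\theta)<\dist(\Gamma_0,\partial\Gamma)$. So it suffices to prove, for every segment with respect to $x$, that
\begin{equation}\label{app}
H(x,y_\theta)\leq C\max\{H(x,y_0),H(x,y_1)\}.
\end{equation}

Let $y=y_t$ and suppose $a:=H(x,y)>2\max_{i=0,1}H(x,y_i)$. Choose $x_0$ with $H(x_0,y)=0$, and let $\{x_\theta\}$ be the segment with respect to $y$ from $x_0$ to $x_1=x$. Let $\zeta_i$ be the function \eqref{zeta} with $y'=y_i$. Then $\zeta_i(0)\leq0$ and $\zeta_i(1)\geq a/C$. By Step 2 in the proof of Lemma \ref{lem:conv}, $\zeta_i'(1)\geq a/C$. Direct calculation gives
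\[ \zeta_i'(1)=|g^*_s|\,\big[P(x,y_i,u(x)-a)-P(x,y,u(x)-a)\big]\cdot\dot x_1. \]
Since $P_s$ is Lipschitz in $y$, it follows that
\[ \big[P(x,y_i,u(x))-P(x,y,u(x))\big]\cdot\dot x_1\geq a/C-Ca|y_i-y|,\qquad i=0,1. \]
Add these inequalities with weights $1-t$ and $t$. The left sides cancel by the definition of $y_t$, and $|y_0-y|\leq Ct$. So $0\geq a/C-Cta$, which is impossible if $t\leq t_0$ for a fixed $t_0\in(0,1)$.

Thus \eqref{app} holds with constant $2$ for $\theta\leq t_0$. Repeat the argument on the segment from $y_{t_0}$ to $y_1$, and so on. After a bounded number of steps we have \eqref{app} for $\theta\leq\frac12$. The case $\theta\geq\frac12$ follows by symmetry.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. I. \emph{Comm. Pure Appl. Math.}, 12:623--727, 1959.

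\bibitem{C90} L. A. Caffarelli. Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation. \emph{Ann. of Math.}, 131:135--150, 1990.

\bibitem{C92} L. A. Caffarelli. Boundary regularity of maps with convex potentials. \emph{Comm. Pure Appl. Math.}, 45:1141--1151, 1992.

\bibitem{C96} L. A. Caffarelli. Boundary regularity of maps with convex potentials. II. \emph{Ann. of Math.}, 144:453--496, 1996.

\bibitem{CF} S. Chen and A. Figalli. Boundary $\epsilon$-regularity in optimal transportation. \emph{Adv. Math.}, 273:540--567, 2015.

\bibitem{CLW26} S. Chen, Y. Li and X. Wang. Global $W^{2,p}$ regularity in optimal transport. arXiv:2607.24666, 2026.

\bibitem{CLW21} S. Chen, J. Liu and X.-J. Wang. Global regularity for the Monge--Amp\`ere equation with natural boundary condition. \emph{Ann. of Math.}, 194:745--793, 2021.

\bibitem{CW} S. Chen and X.-J. Wang. Strict convexity and $C^{1,\alpha}$ regularity of potential functions in optimal transportation under condition A3w. \emph{J. Differential Equations}, 260:1954--1974, 2016.

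\bibitem{CT} T. C. Collins and F. Tong. Boundary regularity of optimal transport maps on convex domains. arXiv:2507.05395, 2025.

\bibitem{D} P. Delano\"e. Classical solvability in dimension two of the second boundary-value problem associated with the Monge--Amp\`ere operator. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 8:443--457, 1991.

\bibitem{F} A. Figalli. \emph{The Monge--Amp\`ere equation and its applications}. European Mathematical Society, 2017.

\bibitem{FKM} A. Figalli, Y.-H. Kim and R. J. McCann. H\"older continuity and injectivity of optimal maps. \emph{Arch. Ration. Mech. Anal.}, 209:747--795, 2013.

\bibitem{FM} L. Forzani and D. Maldonado. Properties of the solutions to the Monge--Amp\`ere equation. \emph{Nonlinear Anal.}, 57:815--829, 2004.

\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.

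\bibitem{GO} M. Goldman and F. Otto. A variational proof of partial regularity for optimal transportation maps. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 53:1209--1233, 2020.

\bibitem{GK15} N. Guillen and J. Kitagawa. On the local geometry of maps with $c$-convex potentials. \emph{Calc. Var. Partial Differential Equations}, 52:345--387, 2015.

\bibitem{GK17} N. Guillen and J. Kitagawa. Pointwise estimates and regularity in geometric optics and other generated Jacobian equations. \emph{Comm. Pure Appl. Math.}, 70:1146--1220, 2017.

\bibitem{HW} Y. Hong and F. Wang. Boundary $C^{2,\gamma}$ regularity for optimal transport potentials under the A3s MTW condition. arXiv:2611.24027, 2026.

\bibitem{JLLS} F. Jiang, J. Liu, J. Lu and C. Sun. Global regularities for the Dirichlet problem of Monge--Amp\`ere type equations. arXiv:2611.32891, 2026.

\bibitem{JT} F. Jiang and N. S. Trudinger. On the second boundary value problem for Monge--Amp\`ere type equations and geometric optics. \emph{Arch. Ration. Mech. Anal.}, 229:547--567, 2018.

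\bibitem{L} G. Loeper. On the regularity of solutions of optimal transportation problems. \emph{Acta Math.}, 202:241--283, 2009.

\bibitem{MTW} X.-N. Ma, N. S. Trudinger and X.-J. Wang. Regularity of potential functions of the optimal transportation problem. \emph{Arch. Ration. Mech. Anal.}, 177:151--183, 2005.

\bibitem{MO} T. Miura and F. Otto. Sharp boundary $\epsilon$-regularity of optimal transport maps. arXiv:2002.08668, 2020.

\bibitem{OAI} OpenAI. Uniform bi-H\"older transport from weak MTW. Preprint, github.com/openai/math, 2026.

\bibitem{OPR} F. Otto, M. Prod'homme and T. Ried. Variational approach to regularity of optimal transport maps: general cost functions. arXiv:2007.11549, 2020.

\bibitem{R} C. Rankin. \emph{Regularity and uniqueness results for generated Jacobian equations}. PhD thesis, The Australian National University, 2021. arXiv:2201.02266.

\bibitem{R22} C. Rankin. First and second derivative H\"older estimates for generated Jacobian equations. arXiv:2204.07917, 2022.

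\bibitem{R23} C. Rankin. Strict $g$-convexity for generated Jacobian equations with applications to global regularity. \emph{SIAM J. Math. Anal.}, 55:5685--5714, 2023.

\bibitem{S} O. Savin. Global $W^{2,p}$ estimates for the Monge--Amp\`ere equation. \emph{Proc. Amer. Math. Soc.}, 141:3573--3578, 2013.

\bibitem{T14} N. S. Trudinger. On the local theory of prescribed Jacobian equations. \emph{Discrete Contin. Dyn. Syst.}, 34:1663--1681, 2014.

\bibitem{T22} N. S. Trudinger. A note on second derivative estimates for Monge--Amp\`ere type equations. arXiv:2204.01039, 2022.

\bibitem{TW} N. S. Trudinger and X.-J. Wang. On the second boundary value problem for Monge--Amp\`ere type equations and optimal transportation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.}, 8:143--174, 2009.

\bibitem{U} J. Urbas. On the second boundary value problem for equations of Monge--Amp\`ere type. \emph{J. Reine Angew. Math.}, 487:115--124, 1997.

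\end{thebibliography}

\end{document}
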